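# Gram polynomials, greatest common divisors and the parallel complexity of integer linear algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We first show that the squares of the determinantal divisors of an integer matrix are the contents of the coefficients of one characteristic polynomial over $\mathbb Z[s,t]$. We then determine the deterministic parallel complexity of linear algebra over $\mathbb Z$, relative to that of the gcd. Under $\mathrm{NC}^2$ reductions, deciding whether $Ax=b$ has an integer solution is equivalent to the same question for $ax+by=c$. Computing the Smith form is equivalent to computing the gcd of two integers, and computing it with unimodular multipliers is equivalent to the extended gcd. In contrast, the Hermite form is P-complete, already for triangular matrices with entries in $\{0,1,2,3\}$.

## 1 Introduction

All integers are written in binary. We write $\mathrm{NC}^i$ for the functions computed by logspace-uniform Boolean circuits of polynomial size and depth $O(\log^i N)$, where $N$ is the input length.

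The following standard facts will be used without comment [Ber, BCP, HAB, Mul].

**Fact 1.1.** *These operations are in $\mathrm{NC}^2$:*

- *iterated sums and products, Euclidean division and square roots of integers;*
- *the rank of an integer matrix;*
- *iterated products, characteristic polynomials and adjugates of matrices over $\mathbb Z$, or over $\mathbb Z[s,t]$ in dense representation.*

Linear systems, Hermite forms and Smith forms over $\mathbb Z$ can be computed in polynomial time [KB]. Their analogues for univariate polynomials over a field have fast parallel algorithms [KKS, Vil]. Over $\mathbb Z$, the $1\times2$ case already involves the gcd, whose membership in NC is a long-standing open problem [GHR]. Allender, Beals and Ogihara [ABO] discuss this contrast between rational and integer solutions.

We settle the question of whether the gcd is the *only* obstacle to deterministic parallel algorithms for these problems. We do not decide whether the gcd itself is in NC.

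Three problems about a pair of integers serve as reference points.

- DIO: given $a,b,c$, decide whether $ax+by=c$ has an integer solution.
- GCD: given $a,b$, compute $\gcd(a,b)$.
- EGCD: given $a,b$, find $u,v$ with $ua+vb=\gcd(a,b)$ and $|u|,|v|\le\max(|a|,|b|)$.

A problem *reduces* to another if it can be solved in a bounded number of stages, each being either an $\mathrm{NC}^2$ computation or polynomially many simultaneous calls to the other problem. This relation is transitive. Two problems are *equivalent* if each reduces to the other. For $i\ge2$, one of them is then in $\mathrm{NC}^i$ if and only if the other is.

Let $A\in\mathbb Z^{m\times n}$ have rank $r$. Its *determinantal divisor* $\Delta_k(A)$ is the gcd of its minors of order $k$, with $\Delta_0=1$. Its *invariant factors* are $d_k=\Delta_k/\Delta_{k-1}$ for $1\le k\le r$. Its *Smith form* is the $m\times n$ matrix $S$ with diagonal $d_1,\dots,d_r,0,\dots,0$ and zeros elsewhere. *Multipliers* are unimodular matrices $U,V$ with $UAV=S$. The *content* of an integer polynomial is the gcd of its coefficients. We put $Q_m(s)=\mathrm{diag}(s,s^2,\dots,s^m)$.

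Here are the main results.

**Theorem 2.3.** *Write $\det\bigl(I_n+Z\,Q_n(t)A^{\mathsf T}Q_m(s)A\bigr)=\sum_k g_k(s,t)Z^k$. For every $k$, the content of $g_k$ is $\Delta_k(A)^2$.*

**Theorems 4.1, 4.2 and 4.6.**

1. *Computing the Smith form of an integer matrix is equivalent to* GCD.
2. *Deciding whether a linear system has an integer solution is equivalent to* DIO.
3. *Computing the Smith form with multipliers is equivalent to* EGCD.

Along the way, we reduce to EGCD the computation of all solutions of a system, and of a basis of a lattice given by generators. One consequence needs no oracle.

**Corollary 4.3.** *Solvability of $Ax\equiv b \pmod N$ can be decided in $\mathrm{NC}^2$ when the prime divisors of $N$ are given, whatever their size and multiplicity.*

The Hermite form behaves differently. It can reduce to EGCD only if all of P does.

**Theorems 5.1 and 5.2.** *Computing the Hermite form is P-complete. Nevertheless, every lattice of rank $n$ in $\mathbb Z^n$ has another canonical triangular basis, computable in $\mathrm{NC}^3$ from any triangular basis.*

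For invariant factors and for the solution of a system, randomized reductions to gcd computations can be drawn from Giesbrecht's algorithms [Gie1, Gie2]. The deterministic equivalences appear to be new. The proofs use Mulmuley's diagonal weights [Mul] and a Cramer identity from [DGLQ]. Further attributions are given in Section 5.3.

## 2 Gram polynomials and determinantal divisors

### 2.1 The dominant minor

**Notation 2.1.** Let $A$ be an $m\times n$ matrix over a commutative ring. For a set $\alpha$ of rows and a set $\beta$ of columns of the same size, put $\mu_{\alpha\beta}=\det A_{\alpha\beta}$. Write $\sigma(\alpha)$ for the sum of the elements of $\alpha$, and $[k]=\{1,\dots,k\}$. Define
$$A^\circ=Q_n(t)\,A^{\mathsf T}\,Q_m(s),\qquad \det(I_n+ZA^\circ A)=\sum_{k\ge0} g_kZ^k .$$
The $g_k=g_k(A)$ are the *Gram polynomials* of $A$.

By the Cauchy–Binet formula,
$$g_k=\sum_{|\alpha|=|\beta|=k}\mu_{\alpha\beta}^2\,s^{\sigma(\alpha)}t^{\sigma(\beta)}. \tag{1}$$
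Over $\mathbb Z$, all the $g_k$ can be computed in $\mathrm{NC}^2$.

Let $K$ be a field with a valuation $v$ and value group $\Gamma$. Order $\Gamma\times\mathbb Z\times\mathbb Z$ lexicographically, and put
$$w\Bigl(\sum c_{ab}s^at^b\Bigr)=\min_{c_{ab}\ne0}\,(v(c_{ab}),a,b),\qquad w(0)=\infty .$$
The minimum is attained at exactly one monomial, and the minimal monomial of a product is the product of the minimal monomials. Thus $w$ extends to a valuation of $K(s,t)$.

**Lemma 2.2** (dominant minor). *Let $A\in K^{m\times n}$ have rank $r$. There are distinct rows $i_1,\dots,i_r$ and distinct columns $j_1,\dots,j_r$ with the following property. For each $k\le r$, the pair*
$$\alpha_k=\{i_1,\dots,i_k\},\qquad \beta_k=\{j_1,\dots,j_k\}$$
*is the unique minimizer of $(v(\mu_{\alpha\beta}),\sigma(\alpha),\sigma(\beta))$ among the nonzero minors of order $k$.*

**Proof.** Put $M_1=Q_m(s)AQ_n(t)$. The triple in the statement is $w(\det (M_1)_{\alpha\beta})$.

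We perform Gaussian elimination on $M_1$. If $M_l\ne0$, let $\pi_l$ be an entry of least valuation, in position $(i_l,j_l)$. Let $x_l$ be column $j_l$ of $M_l$ divided by $\pi_l$, and let $y_l$ be row $i_l$ divided by $\pi_l$. Set
$$M_{l+1}=M_l-\pi_lx_ly_l .$$
This lowers the rank by one, clears row $i_l$ and column $j_l$, and preserves zero rows and columns.

By induction, entry $(i,j)$ of every $M_l$ lies in $K\,s^it^j$. The nonzero entries of $M_l$ therefore have pairwise distinct valuations. This has two consequences.

- Apart from their entry $1$ in position $i_l$, respectively $j_l$, the vectors $x_l$ and $y_l$ have all their entries in the maximal ideal $\mathfrak m$ of $w$.
- Every entry of $M_{l+1}$ has valuation greater than $w(\pi_l)$. Hence $w(\pi_1)<\dots<w(\pi_r)$.

Let $X$ have columns $x_1,\dots,x_r$, and let $Y$ have rows $y_1,\dots,y_r$. Then $M_1=X\,\mathrm{diag}(\pi_1,\dots,\pi_r)\,Y$, so
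$$\frac{\det (M_1)_{\alpha\beta}}{\pi_1\cdots\pi_k}=\sum_{\gamma\subset[r],\ |\gamma|=k}\det X_{\alpha\gamma}\;\frac{\prod_{l\in\gamma}\pi_l}{\pi_1\cdots\pi_k}\;\det Y_{\gamma\beta}.$$
The terms with $\gamma\ne[k]$ lie in $\mathfrak m$. Modulo $\mathfrak m$, the remaining term is $\pm1$ if $(\alpha,\beta)=(\alpha_k,\beta_k)$, and $0$ otherwise. ∎

### 2.2 The content of a Gram polynomial

**Theorem 2.3.**

1. *In the situation of Lemma 2.2, let $\delta_k$ be the least valuation of a minor of order $k\le r$. Then*
$$w(g_k)=(2\delta_k,\ \sigma(\alpha_k),\ \sigma(\beta_k)).$$
2. *For an integer matrix $A$ and every $k$, the content of $g_k(A)$ is $\Delta_k(A)^2$.*

**Proof.** By Lemma 2.2, the term of (1) indexed by $(\alpha_k,\beta_k)$ has strictly smaller valuation than every other term. This proves 1.

In particular, the least valuation of a coefficient of $g_k$ is $2\delta_k$. Applying this to every $p$-adic valuation $v_p$ of $\mathbb Q$ gives 2 for $k\le r$. For $k>r$, both sides vanish. ∎

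The usual one-variable weighting corresponds to $s=1/t$, and it does not have this property. For $A=I_2$ it gives $g_1=2$, whereas here $g_1=st+s^2t^2$.

**Corollary 2.4.** *Given an integer matrix $A$ of rank $r$ and a prime $p$, one can compute in $\mathrm{NC}^2$ the numbers $v_p(\Delta_k(A))$ for $k\le r$, and the rows $i_1,\dots,i_r$ of Lemma 2.2 for $v_p$.*

**Proof.** The valuation of an integer is found by testing all relevant powers of $p$ simultaneously. So $w(g_k)$, and with it $\delta_k=v_p(\Delta_k)$, can be read from the coefficients of $g_k$.

Replacing row $i$ of $A$ by zero deletes from (1) exactly the terms with $i\in\alpha$. This increases $w(g_k)$ if $i\in\alpha_k$, and leaves it unchanged otherwise. Carry out this test for all $i$ and $k$. Then $i_k$ is the element of $\alpha_k\setminus\alpha_{k-1}$. ∎

### 2.3 A generalized inverse adapted to integer solutions

Let $\mathrm{Adj}_{\alpha\beta}(A)$ be the $n\times m$ matrix that has the adjugate of $A_{\alpha\beta}$ in rows $\beta$ and columns $\alpha$, and zeros elsewhere.

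We use the following identities of Díaz-Toca, González-Vega, Lombardi and Quitté [DGLQ]. They hold over any commutative ring, for any $m\times n$ matrix $A$ and any $n\times m$ matrix $A^\circ$, with $\det(I_n+ZA^\circ A)=\sum g_kZ^k$. For $r\ge1$,
$$G:=\sum_{j=0}^{r-1}(-1)^jg_{r-1-j}\,(A^\circ A)^jA^\circ=\sum_{|\alpha|=|\beta|=r}\det(A^\circ_{\beta\alpha})\,\mathrm{Adj}_{\alpha\beta}(A). \tag{2}$$
If all minors of $A$ of order $r+1$ vanish, then
$$AGA=g_r\,A. \tag{3}$$

Now let $A$ be an integer matrix of rank $r\ge1$, with $A^\circ$ as in Notation 2.1. Write $G=\sum G_{ab}s^at^b$ and $g_r=\sum g_{r,ab}s^at^b$. The first expression in (2) computes $G$ in $\mathrm{NC}^2$. By Theorem 2.3, there are integers $u_{ab}$ with
$$\sum u_{ab}\,g_{r,ab}=\Delta_r(A)^2. \tag{4}$$

**Proposition 2.5.** *Put $B=\Delta_r(A)^{-2}\sum u_{ab}G_{ab}\in\mathbb Q^{n\times m}$.*

1. *We have $ABA=A$, and $BA$ has integer entries.*
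2. *The system $Ax=b$ has an integer solution if and only if $Bb$ is one. In that case its integer solutions are the vectors $Bb+(I_n-BA)z$ with $z\in\mathbb Z^n$.*

**Proof.** Comparing coefficients in (3) gives $AG_{ab}A=g_{r,ab}A$. With (4), this gives $ABA=A$.

By Cramer's rule, every entry of $\mathrm{Adj}_{\alpha\beta}(A)\,A$ is zero or, up to sign, a minor of $A$ of order $r$. Also, $\det(A^\circ_{\beta\alpha})=\mu_{\alpha\beta}s^{\sigma(\alpha)}t^{\sigma(\beta)}$. The second expression in (2) therefore shows that $\Delta_r^2$ divides every $G_{ab}A$. This proves 1.

If $b=Ax$ with $x$ integral, then $Bb=BAx$ is integral, $ABb=b$, and $x=Bb+(I_n-BA)x$. Together with $A(I_n-BA)=0$, this proves 2. ∎

## 3 Ordering a matrix at several primes at once

### 3.1 A short list of unimodular matrices

**Definition 3.1.** An integer matrix $A$ of rank $r$ is *ordered at the prime $p$* if, for every $k\le r$, its first $k$ rows contain a minor of order $k$ with valuation $v_p(\Delta_k(A))$.

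By Lemma 2.2, a permutation of the rows achieves this for any one prime. We need it for all primes dividing an integer whose factorization is unknown.

**Lemma 3.2.** *Let $P,P'$ be unimodular with $P\equiv P'\pmod p$. Then $PA$ is ordered at $p$ if and only if $P'A$ is.*

**Proof.** We have $\Delta_k(PA)=\Delta_k(A)$, and
$$\frac{\det (PA)_{[k]\beta}}{\Delta_k(A)}=\sum_{\alpha}\det P_{[k]\alpha}\;\frac{\mu_{\alpha\beta}}{\Delta_k(A)} . \tag{5}$$
The quotients on the right are integers. So the residue of (5) modulo $p$ depends only on $P$ modulo $p$. ∎

**Theorem 3.3.** *Given $A\in\mathbb Z^{m\times n}$ and an integer $N\ne0$, one can compute in $\mathrm{NC}^2$ a list of matrices in $\mathrm{SL}_m(\mathbb Z)$ such that, for at least one $P$ in the list, $PA$ is ordered at every prime dividing $N$.*

**Proof.** Let $\ell$ be the bit length of $|N|$, so that $N$ has at most $\ell$ prime divisors. Put $M=m^3\ell+1$. Call a prime *small* if it is at most $M$, and let $\Pi$ be the product of the small primes.

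*Small primes.* Let $p$ be small. Corollary 2.4 provides a row permutation that orders $A$ at $p$. Write it as a product of at most $m$ transpositions, cycle by cycle.

The integer $e_p=(\Pi/p)^{p-1}$ is $1$ modulo $p$ and $0$ modulo every other small prime. Replace each transposition by the matrix that acts on its two coordinates as
$$\begin{pmatrix}1&e_p\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-e_p&1\end{pmatrix}\begin{pmatrix}1&e_p\\0&1\end{pmatrix}$$
and fixes the others. Modulo $p$, this block is $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

The resulting product $R_p\in\mathrm{SL}_m(\mathbb Z)$ is congruent modulo $p$ to the required permutation matrix, up to signs of rows. It is congruent to $I_m$ modulo the other small primes. Let $R$ be the product of all the $R_p$. By Lemma 3.2, $A'=RA$ is ordered at every small prime.

*Large primes.* Let $T(x)$ be the upper unitriangular $m\times m$ matrix with entries
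$$T(x)_{ij}=\binom{j-1}{i-1}x^{j-i}\qquad(i\le j).$$
For $\alpha=\{a_1<\dots<a_k\}$, Vandermonde's formula gives
$$\det T(x)_{[k]\alpha}=c_\alpha\,x^{\sigma(\alpha)-k(k+1)/2},\qquad c_\alpha=\frac{\prod_{i<j}(a_j-a_i)}{0!\,1!\cdots(k-1)!}.$$
No prime greater than $m$ divides the integer $c_\alpha$.

Fix a prime $p>M$ dividing $N$, and fix $k$ with $1\le k\le \operatorname{rank}A$. Let $(\alpha_k,\beta_k)$ be the pair of Lemma 2.2 for $A'$ and $v_p$. Write $\mu'$ for the minors of $A'$, and consider the integer polynomial
$$f(x)=\frac{\det (T(x)A')_{[k]\beta_k}}{\Delta_k(A)}=\sum_\alpha c_\alpha\,\frac{\mu'_{\alpha\beta_k}}{\Delta_k(A)}\,x^{\sigma(\alpha)-k(k+1)/2}.$$
The term of $\alpha_k$ is nonzero modulo $p$. By the uniqueness in Lemma 2.2, every other term that is nonzero modulo $p$ has $\sigma(\alpha)>\sigma(\alpha_k)$. Hence $f$ is nonzero modulo $p$. Its degree is at most $m^2$.

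The numbers $\Pi\tau$ for $1\le\tau\le M$ are distinct modulo $p$. So $p$ divides $f(\Pi\tau)$ for at most $m^2$ values of $\tau$. Taking all $p$ and $k$ into account excludes at most $m^3\ell<M$ values.

*The list.* Output $P_\tau=T(\Pi\tau)R$ for $1\le\tau\le M$. If $\tau$ is not excluded, then $P_\tau A$ is ordered at the large primes dividing $N$. It is also ordered at the small primes, by Lemma 3.2, because $T(\Pi\tau)\equiv I_m\pmod\Pi$.

The large primes occur only in the analysis. The construction uses Corollary 2.4 for at most $M$ primes, and products of polynomially many integers and matrices. It is therefore in $\mathrm{NC}^2$. ∎

### 3.2 From a list of integers to a pair

**Corollary 3.4.** *Let $a_1,\dots,a_m$ be integers with gcd $d$. Deciding whether $d$ divides a given integer $c$ reduces to* DIO. *Computing $d$ reduces to* GCD. *Writing $d$ as an integer combination of the $a_i$ reduces to* EGCD. *In each case, one stage of simultaneous calls suffices.*

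**Proof.** We may assume that some $a_i$ is nonzero; call it $N$. Apply Theorem 3.3 to $N$ and the column $a=(a_1,\dots,a_m)^{\mathsf T}$. Let $b_\tau$ be the first entry of $P_\tau a$, which is a known integer combination of the $a_i$.

Every $\gcd(N,b_\tau)$ is a positive multiple of $d$. For some $\tau$, we have $v_p(b_\tau)=v_p(d)$ for all $p\mid N$, and then $\gcd(N,b_\tau)=d$.

Thus $d$ divides $c$ if and only if one of the equations $Nx+b_\tau y=c$ is solvable. Moreover $d=\min_\tau\gcd(N,b_\tau)$, and a Bézout relation for a minimizing pair gives one for the $a_i$. ∎

## 4 Linear systems and the Smith form

The zero matrix is a trivial case, so we assume throughout that $A$ has rank $r\ge1$.

### 4.1 Invariant factors and solvability

**Theorem 4.1.** *Computing the Smith form of an integer matrix is equivalent to* GCD.

**Proof.** Compute $g_1,\dots,g_r$, and then their contents by Corollary 3.4. By Theorem 2.3, the square roots of these contents are $\Delta_1,\dots,\Delta_r$. Their successive quotients are the invariant factors.

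Conversely, the Smith form of $(a\ \ b)$ is $(\gcd(a,b)\ \ 0)$. ∎

**Theorem 4.2.** *Deciding whether $Ax=b$ has an integer solution is equivalent to* DIO.

**Proof.** First check that $(A\,|\,b)$ has rank $r$; otherwise there is no solution. The column lattices of $A$ and $(A\,|\,b)$ then lie in the lattice $A\mathbb Q^n\cap\mathbb Z^m$, with respective indices $\Delta_r(A)$ and $\Delta_r(A\,|\,b)$. The first lattice is contained in the second. So the system is solvable if and only if
$$\Delta_r(A)\ \text{ divides }\ \Delta_r(A\,|\,b). \tag{6}$$
By Theorem 2.3, condition (6) says that the content of $g_r(A)$ divides every coefficient of $g_r(A\,|\,b)$. Corollary 3.4 applies to all these coefficients simultaneously.

Conversely, DIO is a special case of the problem. ∎

**Corollary 4.3.** *Given $A$, $b$, an integer $N\ge2$ and its prime divisors, solvability of $Ax\equiv b\pmod N$ can be decided in $\mathrm{NC}^2$.*

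**Proof.** Apply criterion (6) to the matrix $(A\,|\,NI_m)$. Its rank is $m$, and its divisor $\Delta_m$ divides $N^m$. It is therefore enough to compare valuations at the given primes, which Corollary 2.4 does. ∎

### 4.2 Solutions and bases

**Proposition 4.4.** *Finding an integer solution of $Ax=b$ when one exists, together with generators of the integer kernel of $A$, reduces to* EGCD.

**Proof.** Corollary 3.4 provides the relation (4). Then apply Proposition 2.5. ∎

**Proposition 4.5.** *Computing $V\in\mathrm{GL}_n(\mathbb Z)$ with $AV=(H\,|\,0)$, where the $r$ columns of $H$ form a basis of $A\mathbb Z^n$, reduces to* EGCD.

*If $A$ has full row rank, the matrix $H$ obtained is lower triangular. Its diagonal entries $h_1,\dots,h_r$ are positive, and $h_1\cdots h_k$ is the gcd of the minors of order $k$ in the first $k$ rows of $A$.*

**Proof.** By simultaneous rank computations, select the $r$ rows of $A$ that are not in the span of the preceding rows. Let $A^{(k)}$ consist of the first $k$ selected rows, and put $\Lambda_k=A^{(k)}\mathbb Z^n$. This lattice has index $\eta_k=\Delta_k(A^{(k)})$ in $\mathbb Z^k$. Theorem 4.1 computes all the $\eta_k$. We put $\eta_0=1$.

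Forgetting the last coordinate maps $\Lambda_k$ onto $\Lambda_{k-1}$. The kernel of this map is therefore generated by $(0,\dots,0,h_k)^{\mathsf T}$, where $h_k=\eta_k/\eta_{k-1}$. Using Proposition 4.4, solve simultaneously the $r$ systems
$$A^{(k)}x_k=(0,\dots,0,h_k)^{\mathsf T},\qquad x_k\in\mathbb Z^n .$$

Let $X$ have columns $x_1,\dots,x_r$. The matrix $A^{(r)}X$ is lower triangular with determinant $\eta_r$, so its columns form a basis of $\Lambda_r$. Projection on the selected rows is an isomorphism from $A\mathbb Z^n$ onto $\Lambda_r$. Hence the columns of $H=AX$ form a basis of $A\mathbb Z^n$.

The matrix $C=(A^{(r)}X)^{-1}A^{(r)}$ has integer entries, satisfies $CX=I_r$, and has the same kernel as $A$. Thus
$$\mathbb Z^n=X\mathbb Z^r\oplus\ker A,\qquad \ker A=(I_n-XC)\,\mathbb Z^n .$$
If $r=n$, take $V=X$. Otherwise, apply the construction of $H$ to the matrix $I_n-XC$. It gives a basis $K$ of $\ker A$, and we take $V=(X\,|\,K)$. ∎

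### 4.3 Computing the multipliers

The algorithm has four steps.

1. Apply Proposition 4.5 to $A$, and then to the transpose of the resulting $H$. This gives unimodular $U_0,V_0$ with
$$U_0AV_0=\begin{pmatrix}A_0&0\\0&0\end{pmatrix},$$
where $A_0$ is nonsingular of order $r$. Compute its Smith form $S_0=\mathrm{diag}(d_1,\dots,d_r)$ by Theorem 4.1.

2. Apply Theorem 3.3 to $A_0$ and $N=\det A_0$, obtaining matrices $P_\tau$.

3. For all $\tau$ simultaneously, use Proposition 4.5 to find a unimodular $V_\tau$ such that $H_\tau=P_\tau A_0V_\tau$ is lower triangular. Select the first $\tau$ for which the diagonal of $H_\tau$ is $d_1,\dots,d_r$.

4. Put $L=H_\tau S_0^{-1}$ and output
$$U=\begin{pmatrix}L^{-1}P_\tau&0\\0&I_{m-r}\end{pmatrix}U_0,\qquad V=V_0\begin{pmatrix}V_\tau&0\\0&I_{n-r}\end{pmatrix}.$$

**Theorem 4.6.** *This algorithm returns multipliers for the Smith form of $A$. Computing the Smith form with multipliers is equivalent to* EGCD.

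**Proof.** We first check that step 3 finds some $\tau$. Take $\tau$ such that $P_\tau A_0$ is ordered at every prime dividing $N$, and let $h_1,\dots,h_r$ be the diagonal of $H_\tau$. By Proposition 4.5, the positive integers $h_1\cdots h_k$ and $\Delta_k(A_0)$ have the same valuation at these primes. Both divide $N$, so they are equal. Thus $h_k=d_k$ for all $k$.

Now let $\tau$ be the index selected in step 3. For $i\ge k$, the minor of $H_\tau$ on rows $\{1,\dots,k-1,i\}$ and columns $[k]$ equals
$$d_1\cdots d_{k-1}\,(H_\tau)_{ik}.$$
It is divisible by $\Delta_k(H_\tau)=d_1\cdots d_k$. Hence $d_k$ divides column $k$ of $H_\tau$, and $L$ is a lower unitriangular integer matrix. So $U$ and $V$ are unimodular. Since $L^{-1}P_\tau A_0V_\tau=S_0$, the matrix $UAV$ is the Smith form of $A$.

Each step consists of a bounded number of $\mathrm{NC}^2$ stages and stages of calls to EGCD. Each stage increases the length of the data at most polynomially. So the algorithm is a reduction to EGCD.

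Conversely, multipliers for $(a\ \ b)$ contain a Bézout relation. One Euclidean division brings its coefficients within the required bounds. ∎

## 5 The Hermite form

A nonsingular integer matrix is in *Hermite form* if it is lower triangular with positive diagonal and $0\le H_{ij}<H_{ii}$ for $j<i$. Every lattice of rank $n$ in $\mathbb Z^n$ is generated by the columns of exactly one such matrix.

Proposition 4.5 provides a triangular basis with the correct diagonal. The difficulty lies in reducing the remaining entries.

### 5.1 P-completeness

**Theorem 5.1.** *Deciding whether the bottom left entry of the Hermite form of a nonsingular matrix equals $1$ is P-complete under logspace reductions. This holds even for lower triangular matrices with diagonal $1,2,\dots,2$ and entries in $\{0,1,2,3\}$.*

**Proof.** The problem is in P by [KB]. For hardness, we use the value problem for NAND circuits [GHR]. Such a circuit has nodes $1,\dots,q$. Each node is a constant $0$ or $1$, or the NAND of two earlier nodes, possibly equal. Let $y_j$ be the value of node $j$. The output is $y_q$.

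Define a matrix $A$ with rows and columns indexed by $0,\dots,q+1$ as follows.

- $A_{00}=1$, and $A_{jj}=2$ for $j\ge1$.
- If node $j$ is the constant $\varepsilon$, then $A_{j0}=2\varepsilon$.
- If node $j$ is a gate, then $A_{j0}=3$, and for $1\le i<j$ the entry $A_{ji}$ is the number of wires from $i$ to $j$.
- $A_{q+1,q}=1$.

All other entries are zero. This matrix is computable in logspace.

Let $A_0,\dots,A_{q+1}$ be its columns, and consider the lattice vector
$$h=A_0-\sum_{j=1}^{q}y_jA_j+y_qA_{q+1}.$$
We have $h_0=1$ and $h_{q+1}=y_q$. At a constant node, $h_j=0$. At a gate $j$ with inputs $i,i'$,
$$h_j=3-y_i-y_{i'}-2y_j .$$
This equals $1$, $0$ or $1$ according as $y_i+y_{i'}$ is $0$, $1$ or $2$.

So $h$ has first coordinate $1$ and all other coordinates in $\{0,1\}$. The Hermite form has the same diagonal as $A$, so its first column has these properties too. If the two vectors differed, their difference would have first nonzero coordinate $\pm1$, at an index $j\ge1$. For a lattice vector, that coordinate is a multiple of $A_{jj}=2$.

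Hence $h$ is the first column of the Hermite form, and its last entry is $y_q$. ∎

### 5.2 Another canonical basis

Call a lower triangular integer matrix of order $n$ *balanced* in either of the following cases.

- $n=1$ and its entry is positive.
- $n\ge2$ and it has the form $\begin{pmatrix}H_1&0\\C&H_2\end{pmatrix}$, where $H_1$ has order $\lfloor n/2\rfloor$, both $H_1$ and $H_2$ are balanced, and all entries of $H_2^{-1}C$ lie in $[0,1)$.

**Theorem 5.2.** *Every lattice $\Lambda$ of rank $n$ in $\mathbb Z^n$ has exactly one balanced basis. It can be computed in $\mathrm{NC}^3$ from any lower triangular basis.*

**Proof.** The case $n=1$ is clear. For $n\ge2$, let $\begin{pmatrix}T_1&0\\C_0&T_2\end{pmatrix}$ be a lower triangular basis, with $T_1$ of order $\lfloor n/2\rfloor$. Then $T_1$ is a basis of the projection of $\Lambda$ on the first block of coordinates, and $T_2$ is a basis of the kernel of that projection. These two lattices depend only on $\Lambda$. By induction, they determine $H_1$ and $H_2$.

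The blocks $C$ that complete $H_1,H_2$ to a basis of $\Lambda$ are the matrices $C_0T_1^{-1}H_1+H_2Y$ with $Y$ integral. Exactly one of them gives a balanced matrix, namely
$$C=H_2\,\bigl\{H_2^{-1}C_0T_1^{-1}H_1\bigr\},$$
where the braces denote entrywise fractional parts.

The two recursive calls are independent. There are $\lceil\log_2n\rceil$ levels, each in $\mathrm{NC}^2$. At each level, the largest absolute value of an entry grows by a factor of at most $n$, so all lengths remain polynomial. ∎

### 5.3 Relation to earlier work

Mulmuley [Mul] introduced diagonal matrices of powers of an indeterminate to compute ranks over arbitrary fields. The paper [DGLQ] studies the corresponding one-variable Gram coefficients over commutative rings. It shows that the associated Gram ideals have the same radicals as the determinantal ideals, and coincide with them when the matrix has a generalized inverse over the ring. It also extracts such an inverse from (3) by combining coefficients, as is done in Proposition 2.5. Over $\mathbb Z$, that hypothesis means that all invariant factors equal $1$. Theorem 2.3 gives the exact divisors of an arbitrary matrix.

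Rational generalized inverses that describe all integer solutions go back to Hurt and Waid [HW]. The existence of nested minors of least valuation is classical, and is studied by Murota [Mur]. The point needed here is the uniqueness in Lemma 2.2.

Kaltofen, Krishnamoorthy and Saunders [KKS] obtain the Smith form of a polynomial matrix by triangularizing it after a random unimodular transformation. Section 4.3 follows that scheme, with Theorem 3.3 in place of the random choice. The lowest-term argument for large primes is of the kind used for rank extractors by Gabizon and Raz [GR]. For recent sequential work on multipliers, see [BLS].

Linear congruences were placed in NC by McKenzie and Cook [MC] when the prime powers dividing the modulus are polynomially bounded; see also [AV]. For the decision problem, Corollary 4.3 removes that bound. Finally, the simulation of circuits by successive remainders in Theorem 5.1 is in the spirit of the P-completeness of the iterated mod problem, due to Karloff and Ruzzo [KR].
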